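# Which bubble trees occur for equivariant wave maps? The complete answer for $k=1,2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** By the soliton resolution theorem, a $k$-equivariant wave map $\mathbb R^{1+2}\to\mathbb S^2$ splits asymptotically into radiation and finitely many harmonic map bubbles, each with a sign. For $k\in\{1,2\}$ we determine which numbers and signs occur. A nonempty sequence of signs occurs, in finite or in infinite time, if and only if it alternates. Consequently, every finite energy solution whose polar angle changes by at least $2\pi$ between $r=0$ and $r=\infty$ blows up in finite time. We also obtain what appear to be the first bubble trees for co-rotational ($k=1$) wave maps.

## 1. Introduction

### 1.1 Setting

The polar angle $u(t,r)$ of a $k$-equivariant wave map satisfies
$$r^2u_{tt}=u_{xx}-f(u),\qquad x=\log r,\qquad f(u)=k^2\sin u\cos u. \tag{1.1}$$
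Unless otherwise indicated, spatial integrals and norms use $dx=dr/r$, and $\|\cdot\|$ is the $L^2(dx)$ norm. Write $\vec u=(u,u_t)$ and
$$\|(g,v)\|_{\mathcal E}^2=\|g\|^2+\|g_x\|^2+\|rv\|^2 .$$
The conserved energy is $\pi\int (r^2u_t^2+u_x^2+k^2\sin^2u)$. Finite energy data split into the classes $\mathcal E_{\ell,m}$, defined by $u|_{r=0}=\ell\pi$ and $u|_{r=\infty}=m\pi$. The bubbles are the static solutions $Q_\lambda(r)=2\arctan\big((r/\lambda)^k\big)$, and $Q=Q_1$.

We use the standard finite energy Cauchy theory [ST, SS]. Solutions are unique, propagate at finite speed, and are limits of smooth solutions on compact subintervals of their lifespan $(T_-,T_+)$. They can break down only by concentrating energy at $r=0$.

Put $R(t)=T_+-t$ if $T_+<\infty$, and $R(t)=t/2$ if $T_+=\infty$.

**Theorem A (soliton resolution; [DKMM] for $k=1$, [JL2] for all $k$).** *Let $\vec u(t)\in\mathcal E_{\ell,m}$ solve (1.1). There are $N\ge0$, signs $\iota_1,\dots,\iota_N$ and continuous scales $\lambda_1(t)\ll\dots\ll\lambda_N(t)\ll R(t)$ such that*
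$$\vec u(t)=\Big(\ell\pi+\sum_{j=1}^N\iota_jQ_{\lambda_j(t)},\,0\Big)+\vec u^*(t)+o_{\mathcal E}(1)\qquad (t\to T_+).$$
*If $T_+=\infty$, then $\vec u^*(t)\in\mathcal E_{0,0}$ solves the linearization of (1.1) at $0$. If $T_+<\infty$, then $N\geq1$ and $\vec u^*$ is a fixed finite energy pair whose first component vanishes at $r=0$.*

In both cases $\|\vec u^*(t)\|_{\mathcal E(r\le R(t))}\to0$. We call $(\iota_1,\dots,\iota_N)$ the *pattern* of $u$. Theorem A does not say which patterns occur.

### 1.2 Previous results

Blow-up with one bubble was observed numerically in [BCT] and constructed in [KST, RS, RR]. For $k\ge2$, Jendrej [J] constructed global two-bubble solutions with opposite signs, and Jendrej and Lawrie [JL1] classified the dynamics at their energy.

Jendrej and Krieger [JK] obtained two bubbles in finite time for $k=2$. Krieger and Palacios [KP, Theorems 1.1 and 2.1] showed that for $k=2$ every nonempty alternating pattern occurs with $T_+<\infty$. Hwang and Kim [HK] did the same for $k\ge3$ with $T_+=\infty$. They note that arbitrary $N$ for $k=2$ seems to require further ideas.

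For $k=1$ we know of no earlier example with $N\ge2$. Rodriguez [Ro] excluded pure two-bubbles. Bubble trees do not exist for the $k=1$ harmonic map heat flow [vdH, Ki], nor for the radial energy-critical wave equation in three dimensions [Sh].

Without radiation, energy considerations constrain the signs. We know of no earlier restriction on the pattern of a general solution of (1.1).

### 1.3 New results

**Theorem 1.** *Let $k\in\{1,2\}$. The pattern of every finite energy solution of (1.1) alternates: $\iota_{j+1}=-\iota_j$ for all $j$. This holds both for $T_+<\infty$ and for $T_+=\infty$.*

**Theorem 2.** *Every nonempty alternating pattern is realized by a finite energy solution in each of the following cases:*

- *$k=1$ and $T_+<\infty$;*
- *$k=1$ and $T_+=\infty$;*
- *$k=2$ and $T_+=\infty$.*

The remaining case, $k=2$ with $T_+<\infty$, is [KP]. Thus **for $k\in\{1,2\}$, the patterns that occur are exactly the alternating ones.**

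For a global solution, Theorem A gives $m-\ell=\sum\iota_j$. By Theorem 1 this sum lies in $\{0,\pm1\}$. Using time reversal as well, we obtain a blow-up criterion with no assumption on the size or shape of the data.

**Corollary 3.** *Let $k\in\{1,2\}$ and $|m-\ell|\ge2$. Every solution with data in $\mathcal E_{\ell,m}$ blows up in finite time, in both time directions.*

We do not claim that the data in Theorem 2 are smooth, and we prove nothing for $k\ge3$. For $k\geq3$ the formal same-sign law $\lambda''=-c\lambda^{k-1}\mu^{-k}$ has global solutions with $\lambda\ll\mu=t^{3/4}$, so we do not expect Theorem 1 to extend as stated.

### 1.4 Ideas

Heuristically, radiation pushes a bubble towards collapse. An outer bubble of the same sign pushes in the same direction, so the inner bubble collapses too early for Theorem A to hold. An outer bubble of opposite sign pulls the other way. For $k=1$ this pull can be balanced by making the inner scale oscillate rapidly, as in Kapitza's pendulum.

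Theorem 1 rests on a monotonicity formula that needs no decay rate for the remainder in Theorem A. Correcting a modulation parameter by a quadratic term comes from [RaS, J, JL1]. The positivity we use reflects the repulsive conjugate of the linearized operator, exploited in [RS, RR, HK] and, for another equation, in [KMM]. We apply the conjugation in the smoothing direction, so that finite energy suffices.

For Theorem 2 we insert bubbles one at a time, as in [JK, KP]. We use the classical device of exchanging $t$ and $r$: we prescribe the solution on the axis and solve outwards. No spectral theory is needed.

Throughout, $k\in\{1,2\}$, and $\chi$ is a smooth nonincreasing function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Without an argument, $\chi$ means $\chi(r)$.

## 2. Reduction of Theorem 1 to a local statement

**Proposition 4.** *Let $\varepsilon>0$ be sufficiently small and $I=[-\varepsilon^{-2},\varepsilon^{-2}]$. There is no pair consisting of a smooth solution $u$ on $I$ and a continuous function $\lambda_0:I\to(0,\varepsilon^2]$ such that, for all $t\in I$, the function $g_0=u-Q_{\lambda_0}$ satisfies*
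$$\begin{gathered}-\varepsilon\le g_0\le4\quad\text{for } r\le\varepsilon\lambda_0,\\ \|g_0-\varepsilon r^k\|_{H^1(\varepsilon\lambda_0\le r\le2)}+\|ru_t\|_{L^2(r\le2)}\le\varepsilon^2 .\end{gathered}\tag{2.1}$$

*Proof of Theorem 1.* Suppose that $j$ is the smallest index with $\iota_j=\iota_{j+1}$. After a symmetry $u\mapsto\pm u+n\pi$, the sum of bubbles in Theorem A is
$$B+Q_{\lambda_j}+Q_{\lambda_{j+1}}+\sum_{i>j+1}\iota_iQ_{\lambda_i},\qquad B=\sum_{i<j}(-1)^{j-1-i}(\pi-Q_{\lambda_i}).$$
The sum $B$ is alternating with monotone terms, so $0\le B\le\pi$.

Fix $\varepsilon$ and define $\mu$ by $2\mu^{-k}=\varepsilon$. Take $t_n\to T_+$ and set
$$\sigma_n=\lambda_{j+1}(t_n)/\mu,\qquad u_n(t,r)=u(t_n+\sigma_nt,\sigma_nr).$$
Since $\sigma_n\ll R(t_n)$, the solution $u_n$ is defined on $I$ for large $n$. Let $B_n,\lambda_{0,n},\mu_n$ be the rescaled versions of $B,\lambda_j,\lambda_{j+1}$, so that $\mu_n(0)=\mu$.

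On the largest subinterval of $I$ containing $0$ on which $\mu_n\in[\mu/2,2\mu]$, we have uniformly
$$\vec u_n=(B_n+Q_{\lambda_{0,n}}+Q_{\mu_n},0)+o(1)\quad\text{in }\mathcal E(r\le2).$$
In particular $\partial_tu_n\to0$ in $L^2(1\le r\le2)$. Hence $u_n(t)-u_n(0)\to0$ in that space, which forces $\mu_n\to\mu$ uniformly. By continuity, the subinterval is all of $I$ for large $n$.

Moreover $\lambda_{0,n}\to0$, $\|B_n\|_{H^1(r\ge\varepsilon\lambda_{0,n})}\to0$, and $Q_\mu=\varepsilon r^k+O(\varepsilon^3)$ in $H^1(r\le2)$. So (2.1) holds with room to spare for large $n$. Approximating $u_n$ on $I$ by a smooth solution contradicts Proposition 4. ∎

## 3. Proof of Proposition 4

Suppose that $u$ and $\lambda_0$ exist. All constants in this section are independent of $\varepsilon$ and $u$.

### 3.1 Set-up

For $\lambda>0$ write
$$y=r/\lambda,\qquad S=\sin Q_\lambda=\frac{2y^k}{1+y^{2k}},\qquad \Gamma=\cos Q_\lambda .$$
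Then $\partial_xQ_\lambda=kS$, $S_x=kS\Gamma$, $\Gamma_x=-kS^2$ and $S_{xx}=k^2(1-2S^2)S$.

The quantity $\int S^3\chi(u-Q_\lambda)$ is $O(\varepsilon^2)$ at $\lambda=\lambda_0$. For $|\log(\lambda/\lambda_0)|\le\varepsilon$, its derivative in $\log\lambda$ is $k\int S^4+O(\varepsilon)$. It therefore has a unique zero $\lambda(t)=\lambda_0(1+O(\varepsilon^2))$ in that range, and this zero is smooth in $t$. Set
$$g=\chi(u-Q_\lambda),\qquad v=\chi u_t,\qquad b=\lambda'.$$
Then $\int S^3g=0$, and (2.1) gives
$$-C\varepsilon\le g\le5,\qquad \|rv\|+\|g\|_{H^1(y\ge1)}+\|Sg\|_{L^1\cap L^\infty}+\|ySg\|\lesssim\varepsilon. \tag{3.1}$$

The equations are
$$g_t=v+\frac{kb}\lambda\chi S,\qquad r^2v_t=g_{xx}-f(Q_\lambda+g)+f(Q_\lambda)+\mathcal F. \tag{3.2}$$
The cut-off error $\mathcal F$ is supported in $1\le r\le2$, and equals $-\varepsilon r^k(2k\chi_x+\chi_{xx})+O_{L^2}(\varepsilon^2)$. Hence
$$\|\mathcal F\|\lesssim\varepsilon,\qquad \lambda^{-k}\int S\mathcal F=4k\varepsilon+O(\varepsilon^2). \tag{3.3}$$
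This positive term is the force exerted by the outer bubble.

With $n(g)=g-\sin g\cos g$, we have
$$f(Q_\lambda+g)-f(Q_\lambda)=k^2(1-2S^2)g-\mathcal N=k^2g-\mathcal M,$$
where
$$\mathcal N=2k^2S\Gamma\sin^2g+k^2(1-2S^2)n(g),\qquad |\mathcal M|\lesssim S^2|g|+|g|^3 .$$

Our main unknown is the partial momentum
$$P(t,x)=\lambda^{-k}\int_{-\infty}^xSv\,r^2,\qquad\text{so that}\qquad Sv=\lambda^kr^{-2}P_x .$$
Define the nonnegative quantities
$$\mathcal G=\lambda^k\|P/r\|^2+\lambda^{-k}\|Sg\|^2,\qquad \mathcal C=\lambda^{-k}\int S|g|^3,$$
$$\mathcal B=\lambda^{-k}\int_{y\le1}S|g|^{5/2},\qquad \mathcal O=\int_{y\ge1}r^{-k}g^2 .$$
By (3.1), $\lambda^k\mathcal C\lesssim\varepsilon$.

Differentiating $\int S^3g=0$ gives $|b|\lesssim\lambda|\int S^3v|$. We estimate this directly, and also after writing $S^3v=\lambda^kS^2r^{-2}P_x$ and integrating by parts. This gives
$$|b|\lesssim\varepsilon,\qquad |b|\lesssim\lambda^k\|P/r\|\le(\lambda^k\mathcal G)^{1/2},\qquad |b|\,\|P/r\|\lesssim\mathcal G. \tag{3.4}$$

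### 3.2 The monotonicity formula

Let $J_0=P(t,\infty)$.

**Lemma 5.** *There is a functional $J$ with $|J-J_0|\lesssim\varepsilon\mathcal G^{1/2}$ and*
$$J'\ge3\varepsilon+c(\mathcal G+\mathcal C)-C\varepsilon^{1/2}\mathcal B-C\varepsilon\mathcal O .$$

*Proof.* We have $\partial_t(\lambda^{-k}S)=-\frac{kb}\lambda(1+\Gamma)\lambda^{-k}S$. Therefore
$$P_t=\lambda^{-k}(Sg_x-S_xg)+Z,$$
$$Z=\lambda^{-k}\int_{-\infty}^xS(\mathcal N+\mathcal F)-\frac{k^2b}\lambda\int_{-\infty}^xS^2P-\frac{kb}\lambda(1+\Gamma)P .$$
By (3.3) and (3.4), the first two terms of $Z$ are $O(\mathcal G+\mathcal C+\varepsilon)$ in $L^\infty$. Since $y(1+\Gamma)\le2$, the third is $O(\mathcal G)$ in $L^2$. Thus
$$\Big|\int hZ\Big|\lesssim\|h\|_{L^1\cap L^2}(\mathcal G+\mathcal C+\varepsilon). \tag{3.5}$$

Write $\mathrm{Err}$ for any term of size $O(\varepsilon(\mathcal G+\mathcal C+\varepsilon))$. Letting $x\to\infty$ and using $S|g|\lesssim\varepsilon$, we find
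$$J_0'=4k\varepsilon+2k^2\lambda^{-k}\!\int S^2\Gamma g^2+k^2\lambda^{-k}\!\int S\,n(g)-\frac{k^2b}\lambda\int S^2P+\mathrm{Err}. \tag{3.6}$$

The second and fourth terms have no sign. Both are cancelled by the derivative of
$$J_1=k\int SgP .$$
Indeed, $(Sg)_t=Sv+\frac{kb}\lambda(\chi S^2-S\Gamma g)$, and the three contributions to $J_1'$ are
$$k\int SvP=k\lambda^k\int r^{-2}PP_x=k\lambda^k\|P/r\|^2,$$
$$\frac{k^2b}\lambda\int(\chi S^2-S\Gamma g)P=\frac{k^2b}\lambda\int S^2P+\mathrm{Err},$$
$$k\int SgP_t=-2k^2\lambda^{-k}\int S^2\Gamma g^2+\mathrm{Err}.$$
In the second line we used (3.4) and $\|(1-\chi)yS^2\|+\|ySg\|\lesssim\varepsilon$. In the third we integrated by parts and used (3.5). Adding,
$$(J_0+J_1)'=4k\varepsilon+k\lambda^k\|P/r\|^2+k^2\lambda^{-k}\int S\,n(g)+\mathrm{Err}. \tag{3.7}$$

To recover the other half of $\mathcal G$, set
$$\beta=S^{-2}\int_{-\infty}^xS^3g=-S^{-2}\int_x^\infty S^3g,\qquad J_2=-\int P\beta .$$
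Use the first formula for $y\le1$ and the second for $y\ge1$. On the range of integration, $S(x')^2/S(x)^2\lesssim e^{-2k|x-x'|}$. Hence
$$\|\beta\|_{L^1\cap L^2}+\|y\beta\|\lesssim\varepsilon .$$
Differentiate the same formulas in $t$, and integrate $S^3v=\lambda^kS^2r^{-2}P_x$ by parts. This gives
$$|r\beta_t|\lesssim\lambda^k|P|/r+|b|y|\beta|+e^{-|x|}*\big(\lambda^k|P|/r+|b|yS^2+|b|yS|g|\big).$$
So $\|r\beta_t\|\lesssim\lambda^k\|P/r\|$. Also $Sg_x-S_xg=S^2(g/S)_x$ and $(S^2\beta)_x=S^3g$. It follows that
$$J_2'\ge\lambda^{-k}\|Sg\|^2-C\lambda^k\|P/r\|^2+\mathrm{Err}.$$

Take $J=J_0+J_1+\delta_1J_2$, with $\delta_1$ a small absolute constant. For $|g|\le5$ we have $n(g)\ge c|g|^3-Cg_-^3$, where $g_-=\max(-g,0)\lesssim\varepsilon$. Since $\lambda^{-k}S\le2r^{-k}$,
$$\lambda^{-k}\int Sg_-^3\lesssim\varepsilon^{1/2}\mathcal B+\varepsilon\mathcal O .$$
This proves the differential inequality. Finally, because $k\le2$,
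$$|J_1|+|J_2|\lesssim\varepsilon\lambda\|P/r\|\le\varepsilon\mathcal G^{1/2}. \qquad\blacksquare$$

### 3.3 The region inside the bubble

This region may contain other bubbles, so $g$ need not be small there. For $j>0$ let
$$\mathcal K_jh(x)=\int_{-\infty}^xe^{-j(x-x')}h(x')\,dx' .$$
This operator inverts $\partial_x+j$ and is bounded on every $L^p$. Put
$$z=\mathcal K_{k+2}g,\qquad \varphi=\mathcal K_{k+1}(rv).$$
Then $|z|\lesssim1$ and $\|\varphi\|_{L^2\cap L^\infty}\lesssim\varepsilon$. By (3.2),
$$rz_t=\varphi+kb\,\mathcal K_{k+1}(y\chi S),\qquad r\varphi_t=g_x-kg+\mathcal K_k(\mathcal M+\mathcal F). \tag{3.8}$$
We also have $y^kz=\mathcal K_2(y^kg)$ and $y^k\varphi=\frac12\lambda^k\mathcal K_1\big((1+y^{2k})P_x/r\big)$. Integrating the latter by parts gives
$$\int_{y\le2}S^2(g^2+z^2+\varphi^2)\lesssim\lambda^k\mathcal G. \tag{3.9}$$

**Lemma 6.** *There is a functional $J_3$ with $|J_3|\lesssim\varepsilon\mathcal G^{1/2}$ and*
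$$J_3'\ge c\mathcal B-C(\mathcal G+\mathcal C).$$

*Proof.* Let $\nu=k+\frac12$ and $a_\pm=g-\nu z\pm\varphi$. These functions are bounded. For $y\le2$, equations (3.2) and (3.8) give
$$r\partial_ta_\pm=\pm\big(\partial_xa_\pm+\tfrac12a_\pm-\nu(\nu+1)z\big)+\mathcal R_\pm,$$
$$|\mathcal R_\pm|\lesssim(\lambda^k\mathcal G)^{1/2}S+\mathcal K_k(|g|^3).$$
Here we used (3.4) and $\mathcal K_k(S^2|g|)\lesssim S\|Sg\|$.

For a small absolute constant $\eta>0$, put
$$F(a)=-a^2+\eta|a|^{5/2},\qquad W=y^k\chi(y),$$
$$J_3=\lambda^{-k}\int Wr\,\big(F(a_+)-F(a_-)\big).$$
Since $|F(a_+)-F(a_-)|\lesssim|\varphi|(|a_+|+|a_-|)$, the bound on $|J_3|$ follows from (3.9).

Differentiate and integrate by parts. Terms supported in $1\le y\le2$ are controlled by (3.9), so
$$\begin{aligned}\lambda^kJ_3'={}&\sum_\pm\int W\Big[\tfrac12a_\pm F'(a_\pm)-kF(a_\pm)-\nu(\nu+1)zF'(a_\pm)\pm F'(a_\pm)\mathcal R_\pm\Big]\\&+O\Big(\lambda^k\mathcal G+\varepsilon\sum_\pm\int_{y\le1}y^{k+1}a_\pm^2\Big).\end{aligned}$$
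We treat the terms in turn.

First, for bounded $a$ and small $\eta$,
$$\tfrac12aF'-kF=(k-1)a^2+\eta(\tfrac54-k)|a|^{5/2}\ge\tfrac{k-1}2a^2+\tfrac\eta4|a|^{5/2}.$$
When $k=2$, this absorbs the error $\varepsilon\int_{y\leq1} y^{k+1}a_\pm^2$. When $k=1$, that error is $O(\lambda^k\mathcal G)$ by (3.9).

Second, $a_++a_-=2z_x+3z$. So the quadratic part of $F$ contributes, in the term containing $z$,
$$2\nu(\nu+1)\int Wz(2z_x+3z)=2\nu(\nu+1)(3-k)\int Wz^2+O(\lambda^k\mathcal G).$$
The coefficient $2\nu(\nu+1)(3-k)$ exceeds $7$. For small $\eta$, the other part of $F$ contributes an integrand bounded by $W$ times
$$C\eta|z||a_\pm|^{3/2}\le\tfrac\eta{16}|a_\pm|^{5/2}+z^2 .$$

Third, (3.9) and Young's inequality give
$$\int W|F'(a_\pm)\mathcal R_\pm|\le C\lambda^k\mathcal G+\frac\eta{16}\int W|a_\pm|^{5/2}+C_\eta\int_{y\le2}y^k\,\mathcal K_k(|g|^3)^{5/3}.$$
Since $y^{3k/5}\mathcal K_kh=\mathcal K_{2k/5}(y^{3k/5}h)$, the last integral is at most $C\int_{y\le2}y^k|g|^5\lesssim\lambda^k\mathcal C$.

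The lemma follows, because $|g|^{5/2}\lesssim|a_+|^{5/2}+|a_-|^{5/2}+z^2$. ∎

### 3.4 The region outside the bubble

Let $w=1-\chi(y)$. Then $w_x\ge0$ is supported in $1\le y\le2$, and $w_t=-\frac b\lambda w_x$.

**Lemma 7.** *There is a functional $K$ with $|K|\lesssim\varepsilon\mathcal O^{1/2}+\varepsilon^2$ and*
$$K'\ge\tfrac14\mathcal O-C(\mathcal G+\mathcal C+J_0^2+\varepsilon^2).$$

*Proof for $k=2$.* Put $p=\int_x^\infty v$ and $K=-\int wgp$. Since $\|rp\|\lesssim\|rv\|$, the bound on $|K|$ holds.

From $v=\frac12(1+y^{-4})P_x$ we get
$$p=\tfrac12J_0-\tfrac12(1+y^{-4})P+2\int_x^\infty y^{-4}P .$$
Hence $\|p/y\|_{L^2(y\ge1)}\lesssim|J_0|+\mathcal G^{1/2}$. Also
$$p_t=-r^{-2}(g_x+2g)+\int_x^\infty r^{-2}(\mathcal M+\mathcal F).$$
Therefore
$$\begin{aligned}K'={}&\int(3w-\tfrac12w_x)\frac{g^2}{r^2}-\frac12\int w_xp^2\\&-\frac b\lambda\int(2w\chi S-w_xg)p-\int\frac{\mathcal M+\mathcal F}r\,\mathcal K_1(wg/r).\end{aligned}$$
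The first term is at least $3\mathcal O-C\mathcal G$. Since $|b|/\lambda\lesssim\mathcal G^{1/2}$, the next two are $O(\mathcal G+J_0^2)$. The last is
$$O\big(\mathcal O^{1/2}(\mathcal G^{1/2}+\varepsilon^2\mathcal O^{1/2}+\varepsilon)\big).$$
This proves the claim.

*Proof for $k=1$.* We use a Morawetz functional. Put
$$q=g_x+\tfrac12g,\qquad K_1=-\int w\,rv\,q,\qquad \mathcal O_1=\int_{y\ge1}\varphi^2/r,$$
$$H(t,x,g)=\int_0^g\big(f(Q_\lambda+s)-f(Q_\lambda)-\tfrac s4\big)\,ds .$$
Then $r^2v_t=q_x-\frac12q-H_g+\mathcal F$. With $H_x$ denoting the partial derivative at fixed $g$,
$$\begin{aligned}K_1'={}&\frac12\int w_x\Big(rv^2+\frac{q^2}r+2by\,vq\Big)+\int\frac wr\big(H+\tfrac12gH_g-H_x\big)-\int\frac{w_x}rH\\&-\int\frac wr\mathcal Fq-\frac b\lambda\int w\,rv\,(\partial_x+\tfrac12)(\chi S).\end{aligned}$$
The first integral is nonnegative, since $|b|\lesssim\varepsilon$. For $y\ge1$ we have $S/r\lesssim S^2/\lambda$ and
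$$H+\tfrac12gH_g-H_x=\tfrac34g^2+O(Sg^2+g^4).$$
In the last integral, substitute $rv=\varphi_x+2\varphi$ and integrate by parts. That term is then bounded by
$$C|b|\int_{y\ge1}|\varphi|/r\lesssim(\mathcal G\mathcal O_1)^{1/2}.$$
Thus
$$K_1'\ge\tfrac12\mathcal O-C(\mathcal G+\varepsilon^2)-C(\mathcal G\mathcal O_1)^{1/2}. \tag{3.10}$$

To control $\mathcal O_1$, let $K_2=\int wz\varphi$. By (3.8) and (3.9),
$$K_2'=\int\frac wr\Big[\varphi^2+O(|b\varphi|)+z\big(g_x-g+\mathcal K_1(\mathcal M+\mathcal F)\big)\Big]+O(\mathcal G).$$
For $y\ge1$,
$$|z|+|\mathcal K_1\mathcal M|\lesssim\mathcal K_1(|g|1_{y\ge1})+y^{-1}(\|Sg\|+\lambda\mathcal C).$$
The operator $\mathcal K_1$ is bounded on $L^2(r^{-1}dx)$, and $\lambda\mathcal C\lesssim1$. Hence
$$\int_{y\ge1}r^{-1}\big(z^2+|\mathcal K_1(\mathcal M+\mathcal F)|^2\big)\lesssim\mathcal O+\mathcal G+\mathcal C+\varepsilon^2 .$$
Integrate the term $zg_x$ by parts, using $z_x=g-3z$. Since $b^2/\lambda\lesssim\mathcal G$, we obtain
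$$K_2'\ge\tfrac12\mathcal O_1-C(\mathcal O+\mathcal G+\mathcal C+\varepsilon^2).$$
Take $K=K_1+\delta_2K_2$, with $\delta_2$ a small absolute constant, and use (3.10). Both $K_1$ and $K_2$ are $O(\varepsilon^2)$. ∎

### 3.5 Conclusion

For a small absolute constant $\delta_3$, set
$$L=J+\delta_3J_3+\varepsilon^{1/2}K,\qquad \mathcal D=\mathcal G+\varepsilon^{1/2}\mathcal O .$$
For small $\varepsilon$, Lemmas 5–7 give
$$|L-J_0|\lesssim\varepsilon\mathcal D^{1/2}+\varepsilon^2,\qquad L'\ge\varepsilon+c\mathcal D-C\varepsilon^{1/2}L^2. \tag{3.11}$$

We now show that $\mathcal D$ dominates $L^2$ on average. For $\tau>0$ let
$$\gamma=\lambda^{-k}\int w\,\chi(r/\tau)\,Sg\,r^2 .$$
By Cauchy–Schwarz, $|\gamma|\lesssim\tau\mathcal O^{1/2}$. Moreover,
$$\gamma'=\int w\chi(r/\tau)P_x+O\Big(|b|\lambda^{1-k}\int_{1\le y\le2/\lambda}y^2S^2\Big).$$
The last integral is $O(|\log\lambda|)$ for $k=1$ and $O(1)$ for $k=2$. By (3.4), the error is $O(\mathcal G^{1/2})$ in both cases. We also have
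$$\Big|\int(1-w)P_x\Big|=\Big|\int w_xP\Big|\lesssim\mathcal G^{1/2},\qquad \int_{r\ge\tau}|P_x|\lesssim\varepsilon/\tau .$$
Therefore $|J_0-\gamma'|\lesssim\mathcal G^{1/2}+\varepsilon/\tau$.

Let $I'\subset I$ be an interval with $|I'|\le1/\varepsilon$ on which $L\ge0$. Take $\tau=\varepsilon^{1/4}|I'|$. Integrate the last estimate against a bump function adapted to $I'$, moving the derivative off $\gamma$. With (3.11), this gives
$$|I'|\min_{I'}L\lesssim\Big(|I'|\int_{I'}\mathcal D\,dt\Big)^{1/2}+\varepsilon^{3/4}. \tag{3.12}$$

Time reversal preserves (2.1) and changes the sign of $L$, so we may assume $L(0)\ge0$. By (3.11), $L$ reaches the value $\varepsilon$, or already exceeds it, at some time in $[0,2]$.

Suppose that $L(t_*)=A\ge\varepsilon$ and $I'=[t_*,t_*+1/A]\subset I$. We claim that $L$ reaches $(1+c_*)A$ in $I'$, for an absolute constant $c_*\in(0,1)$.

We may assume $L\le2A$ on $I'$. Then (3.11) gives $L\ge A/2$ there, and (3.12) gives $\int_{I'}\mathcal D\,dt\gtrsim A$. Applying (3.11) again,
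$$L(t_*+1/A)\ge A+cA-C\varepsilon^{1/2}A .$$
This proves the claim.

Iterating, $L$ becomes unbounded before time
$$2+\varepsilon^{-1}\sum_{n\ge0}(1+c_*)^{-n}<\varepsilon^{-2}.$$
But $L$ is continuous on $I$. This contradiction proves Proposition 4, and hence Theorem 1. ∎

## 4. Proof of Theorem 2

The notation of Section 3 is no longer in force. We write $\partial=(\partial_t,\partial_r)$.

### 4.1 Solving outwards from the axis

Let $T\in\{1,\infty\}$, $0\le t_0<T$, and
$$\Omega=\{(t,r):r>0,\ t-r\ge t_0,\ t+r<T\}.$$
We will increase $t_0$ finitely many times. Define
$$\Delta(t,r)=\{(t',s):0<s\le r,\ |t'-t|\le r-s\},\qquad \mathcal I\Sigma(t,r)=\frac12\iint_{\Delta(t,r)}\Sigma\,dt'ds .$$
Then $G=\mathcal I\Sigma$ is the solution of $G_{rr}-G_{tt}=\Sigma$ with zero Cauchy data on $r=0$. It satisfies
$$(\partial_r\pm\partial_t)G(t,r)=\int_0^r\Sigma(t\pm(r-s),s)\,ds. \tag{4.1}$$

Let $\mathcal L=\partial_x^2-r^2\partial_t^2$ and $\mathcal R(U)=\mathcal LU-f(U)$. Suppose that $|h|+r|\partial h|=O(r^{k+2})$ near the axis. Then $U+h$ solves (1.1) exactly when $G=r^{1/2}h$ satisfies
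$$G=\mathcal I\Sigma,\qquad \Sigma=r^{-3/2}\big[f(U+h)-f(U)-\tfrac14h-\mathcal R(U)\big]. \tag{4.2}$$
We will use the elementary bounds
$$|f'(u)-\tfrac14|\le\begin{cases}k^2+\frac14&\text{for all }u,\\ k^2-\frac14&\text{if }\operatorname{dist}(u,\pi\mathbb Z)\le\pi/4.\end{cases} \tag{4.3}$$

**Lemma 8.** *For $\ell\in\mathbb Z$ and $\alpha\in C^\infty([t_0,T))$, equation (1.1) has a unique smooth solution $u=\ell\pi+\alpha(t)r^k+h$ on $\Omega$ such that*
$$|h|+r|\partial h|\lesssim r^{k+2}\sup_{|t'-t|\le r}\big(|\alpha''(t')|+|\alpha(t')|^3\big)\qquad(r\le1).$$

We say that $u$ has *axis data* $(\ell\pi,\alpha)$.

*Proof.* For $U=\ell\pi+\alpha r^k$, we have $\mathcal R(U)=-\alpha''r^{k+2}+O(|\alpha|^3r^{3k})$. Also
$$\mathcal I(r^{k+1/2})=\frac{r^{k+5/2}}{(k+2)^2-\frac14}.$$
By (4.3), on every triangle $\Delta\subset\Omega$, the right side of (4.2) is a contraction in the norm $\sup r^{-k-5/2}|G|$. This gives existence, uniqueness and, by (4.1), the estimate.

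Difference quotients in $t$ satisfy linear equations with the same contraction constant, so all $t$-derivatives exist. The equation then gives smoothness for $r>0$. ∎

### 4.2 Inserting a bubble approximately

Call a pair $(\alpha,\delta)$ of smooth functions *admissible* if $|\alpha|\gtrsim1$, if $|\alpha^{(j)}|\le C_j\delta^{-K_j}$ for every $j\ge0$, and if the following holds:

- For $k=1$: $\delta=1-t$ when $T=1$, and $\delta=e^{-t}$ when $T=\infty$.
- For $k=2$: $T=\infty$, $0<\delta\le1$, $\delta'\to0$ and $|\alpha|\simeq\delta^{-2}$.

We may assume $|\delta'|\le1$. Fix an admissible pair with $\alpha<0$, and let $u$ have axis data $(\pi,\alpha)$.

We will insert a bubble at a scale $\lambda\lesssim\delta^M$, where $M$ is large. Write $X\lessapprox Y$, or $X=O^*(Y)$, if $|X|\le C\delta^{-K}Y$ with $K$ independent of $M$. Only finitely many such $K$ occur. We choose $M$ large in terms of them, and then $t_0$ close to $T$. Thus any fixed positive power of $\lambda$ absorbs the factors $C\delta^{-K}$.

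**Lemma 9.** *There are smooth functions $\lambda(t),\Lambda(t)>0$ and $e(t,r)$ with the following properties, where*
$$r_1=\lambda^{3/8},\qquad \zeta=Q_\Lambda-\pi+e,\qquad U=u+\chi(r/r_1)\zeta .$$

1. *$\Lambda\simeq\lambda$, $\lambda\lesssim\delta^M$ and $\lambda\lesssim e^{-ct}$ for some $c>0$. Also $|\lambda'|\lesssim\lambda/\delta$, $\lambda''\lessapprox\lambda$ and $\Lambda'\lessapprox\lambda^{1/2}$.*
2. *$|e|+r|\partial e|\lessapprox r^k$ for $r\le2r_1$. Near the axis, $r^{-k}e$ is smooth in $(t,r^2)$.*
3. *$\mathcal R(U)$ vanishes for $r\ge2r_1$, and*
$$\mathcal R(U)\lessapprox\lambda^{1/16}r^k\min(1,r/\lambda). \tag{4.4}$$
4. *$\tilde\alpha=\lim_{r\to0}r^{-k}U$ is positive, and $(\tilde\alpha,\tilde\delta)$ is admissible. Here $\tilde\delta=\delta$ for $k=1$, and $\tilde\delta=\Lambda$ for $k=2$.*

*Proof.* Write $y=r/\Lambda$, $S=\sin Q_\Lambda$, $\Gamma=\cos Q_\Lambda$, and
$$\mathcal H=\partial_x^2-k^2+2k^2S^2,\qquad \mathcal R_0[\psi]=\mathcal H\psi-r^2\partial_t^2(Q_\Lambda+\psi).$$
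Given property 2, Lemma 8 and Taylor's formula show that for $r\le2r_1$,
$$\mathcal R(u+\zeta)=\mathcal R_0[e+\alpha r^k]+O^*(r^{k+1}).$$
The last error satisfies (4.4). The cut-off adds an error $O^*(|\zeta|+r|\partial\zeta|)$ supported in $r_1\le r\le2r_1$. So for property 3 it suffices to bound this cut-off error and $\mathcal R_0[e+\alpha r^k]$. We record that
$$\partial_t^2Q_\Lambda=-k\frac{\Lambda''}\Lambda S+\frac{\Lambda'^2}{\Lambda^2}(kS+k^2S\Gamma). \tag{4.5}$$

**The case $k=1$.** Put
$$p(\theta)=2+\cos\theta,\qquad \kappa=\frac1{2\pi}\int_0^{2\pi}\frac{p'^2}{2p}\,d\theta>0,\qquad A=-\alpha/\kappa>0 .$$
Define
$$\lambda=\delta^M,\qquad \omega=(A/\lambda)^{1/2},\qquad \theta'(t)=\omega,\qquad \Lambda=\lambda\,p(\theta).$$
Then $\lambda^{-1/2}\lesssim\omega\lessapprox\lambda^{-1/2}$ and $|\log\lambda|\lessapprox1$. Derivatives of $\log\lambda$, $\log A$ and $\log\omega$ are $O^*(1)$. Property 1 follows, and (4.5) becomes
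$$r^2\partial_t^2Q_\Lambda=Ar\Big[-p''\,yS+\frac{p'^2}pS^2\Big]+O^*(\lambda^{1/2}r\,yS). \tag{4.6}$$

*Inner profile.* We have $\mathcal Hy=2yS^2$. Variation of constants shows that $\mathcal H(y\tau)=-y^2S$ for
$$\tau(y)=-\frac{S(y)}y\int_0^y\frac1{S(s)^2}\Big(2\log(1+s^2)-\frac{2s^2}{1+s^2}\Big)\frac{ds}s .$$
The function $\tau$ is smooth in $y^2$ and vanishes at $0$. As $y\to\infty$,
$$\tau=1-\log y+O(y^{-1}),$$
and this expansion can be differentiated with $y\partial_y$. Set
$$\psi_{\rm in}=Ar\Big[p''\tau(y)+\frac{p'^2}{2p}\Big],\qquad \rho=\lambda^{3/4}.$$
Then $\mathcal H\psi_{\rm in}$ is the main term in (4.6), and $\partial_t^2\psi_{\rm in}\lessapprox r/\lambda$. Hence
$$\mathcal R_0[\psi_{\rm in}]\lessapprox\lambda^{1/2}r\min(1,r/\lambda)\qquad(r\le2\rho). \tag{4.7}$$

Put $z=\omega r$. For large $y$,
$$\psi_{\rm in}=\alpha r+Ar\big[\cos\theta\log z+F(t,\theta)+O(y^{-1})\big], \tag{4.8}$$
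$$F=p''\big(1+\log(\omega\lambda p)\big)+\frac{p'^2}{2p}+\kappa .$$
The mean of $p''\log p$ over a period is $-2\kappa$, so $F$ **has mean zero in** $\theta$. This is the balance between the oscillation and the outer bubble. It is the reason for the choice $A=-\alpha/\kappa$, which requires $\alpha<0$.

*Outer profile.* Write $F=\sum_{n\ne0}F_n(t)e^{in\theta}$. Let $\mathsf J_1,\mathsf Y_1$ be the Bessel functions. Choose $c_0$ so that
$$Y(z):=\pi\mathsf Y_1(z)+\frac2z-c_0\mathsf J_1(z)=z\log z+O(z^3|\log z|)\qquad(z\to0).$$
Define
$$V(t,\theta,z)=Y(z)\cos\theta+\sum_{n\ne0}F_n(t)e^{in\theta}\,\frac2{|n|}\mathsf J_1(|n|z),$$
$$\psi_{\rm out}=\alpha r+\frac A\omega V(t,\theta(t),\omega r).$$
Bessel's equation gives
$$\big((z\partial_z)^2-1-z^2\partial_\theta^2\big)V=2z\cos\theta. \tag{4.9}$$
The coefficients $F_n$ decay rapidly in $n$, so the standard Bessel bounds give:

- For $z\ge1$, $V$ and its partial derivatives of order at most two are $O^*(z^{-1/2})$.
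- For $z\le1$, $V=z(\cos\theta\log z+F)+O^*(z^2)$. The remainder bound persists after applying up to two of $\partial_t,\partial_\theta,z\partial_z$.

For $\rho\le r\le2r_1$, the chain rule yields
$$\partial_t^2\Big(\frac A\omega V(t,\theta(t),\omega r)\Big)=A\omega V_{\theta\theta}+O^*((1+z)^2).$$
By (4.9),
$$(\mathcal L-1)\psi_{\rm out}=2Ar\cos\theta+O^*(r^2(1+z)^2).$$
In the same range, (4.6) gives $r^2\partial_t^2Q_\Lambda=2Ar\cos\theta+O^*(\lambda^{1/2}r)$, and $S^2\psi_{\rm out}\lessapprox\lambda^{1/2}r$. Since $r(1+z)^2\lessapprox\lambda^{1/8}$,
$$\mathcal R_0[\psi_{\rm out}]\lessapprox\lambda^{1/8}r\qquad(\rho\le r\le2r_1). \tag{4.10}$$

*Gluing.* Define $e$ by
$$e+\alpha r=\chi(r/\rho)\psi_{\rm in}+(1-\chi(r/\rho))\psi_{\rm out}.$$
Property 2 follows from the bounds above. On $\rho\le r\le2\rho$ we have $y^{-1}+z\lessapprox\lambda^{1/4}$. By (4.8),
$$|\psi_{\rm in}-\psi_{\rm out}|+r|\partial(\psi_{\rm in}-\psi_{\rm out})|\lessapprox\lambda^{1/4}r$$
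there. This bounds the gluing error.

On $r_1\le r\le2r_1$ we have $z\gtrsim\lambda^{-1/8}$, and hence
$$|\zeta|+r|\partial\zeta|\lessapprox\lambda/r+\lambda^{1/2}+rz^{-1/2}\lessapprox\lambda^{1/16}r .$$
With (4.7) and (4.10), this proves property 3. Finally, $\tilde\alpha=2/\Lambda+Ap'^2/(2p)$ satisfies property 4.

**The case $k=2$.** No oscillation is needed. We take $\lambda=\Lambda$ to be a decaying solution of
$$\Lambda''=\tfrac8\pi|\alpha|\Lambda,$$
which is the leading-order law in [JK, KP].

To construct it, put $\sigma=-\Lambda'/\Lambda$ and $s=\sigma\delta$. The equation becomes
$$\delta s'=s^2-\tfrac8\pi|\alpha|\delta^2+\delta's .$$
For $c_1>0$ small, $c_2$ large and $t_0$ large, the interval $[c_1,c_2]$ is invariant backwards in time. A limit of backward solutions gives a solution with $\sigma\simeq1/\delta$ on $[t_0,\infty)$. By the equation, each derivative of $\sigma$ is bounded by a power of $1/\delta$.

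Let $\Lambda=\exp(-\int_{t_0}^t\sigma\,dt')$. Then $\Lambda\lesssim e^{-ct}$. For every $M$,
$$\big(\log(\Lambda/\delta^M)\big)'=-(s+M\delta')/\delta<0\quad\text{for large }t .$$
This gives property 1.

Put
$$\Xi_1=y^2\big(\tfrac{16}\pi S-8S^2\big),\qquad \Xi_2=y^2(2S+4S\Gamma).$$
We have $\int S\Xi_1=0$, because $\int y^2S^2=\pi/2$ and $\int y^2S^3=1$. We have $\int S\Xi_2=0$, because $S\Xi_2=(y^2S^2)_x$. Consequently
$$\Theta_i=S\int_{-\infty}^xS^{-2}\Big(\int_{-\infty}^{x'}S\Xi_i\Big)dx'$$
solves $\mathcal H\Theta_i=\Xi_i$, is smooth in $y^4$, and satisfies $|\partial_x^j\Theta_i|\lesssim\min(1,y^4)$.

Take $e=\Lambda^2(\alpha\Theta_1+\sigma^2\Theta_2)$, which satisfies property 2. By (4.5), $\mathcal H(e+\alpha r^2)=r^2\partial_t^2Q_\Lambda$. So
$$\mathcal R_0[e+\alpha r^2]=-r^2\partial_t^2(e+\alpha r^2)\lessapprox r^4 .$$
On $r_1\le r\le2r_1$ we have $|\zeta|+r|\partial\zeta|\lessapprox\lambda^2/r^2\lesssim\lambda^{1/2}r^2$. This proves property 3. Finally, $\tilde\alpha=2\Lambda^{-2}+\alpha$ satisfies property 4. ∎

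### 4.3 Passing to an exact solution

**Lemma 10.** *Let $\tilde u$ have axis data $(0,\tilde\alpha)$, and let $h=\tilde u-U$. For some $\gamma>0$,*
$$|h|/r+|\partial h|\lesssim e^{-\gamma(t-r)}(1+r)^{-1/2}\quad\text{on }\Omega. \tag{4.11}$$

*Proof.* By Lemmas 8 and 9, $|h|+r|\partial h|=O(r^{k+2})$ near the axis, locally uniformly in $t$. So (4.2) holds.

*Step 1: the region $r\le\delta(t)/4$.* On $\Delta(t,r)$, the functions $\delta$ and $\lambda$ are comparable to their values at $t$. Let $\bar h(s)$ and $\bar{\mathcal R}(s)$ be the suprema of $|h|$ and $|\mathcal R(U)|$ over the slice of this triangle at radius $s$.

On the triangle, $\operatorname{dist}(U,\pi\mathbb Z)\le\pi/8$ unless $s\simeq\lambda$ or $s\gtrsim\delta^K$. The exceptional set $E$ of radii has logarithmic measure
$$|E|\le C+K|\log\delta| .$$

As long as $\bar h\le\pi/8$, equations (4.2) and (4.3) give $\bar h\le H$, where
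$$s^{1/2}H(s)=\int_0^s(s-s')\,s'^{-3/2}\Big[\big(k^2-\tfrac14+\tfrac121_E\big)\bar h+\bar{\mathcal R}\Big](s')\,ds' .$$
In the variable $x=\log s$, this implies
$$H_{xx}-k^2H\le1_EH+\bar{\mathcal R}.$$
Both $H$ and $H_x$ are $O(s^{k+1})$ as $s\to0$. Integrating with the positive kernel $\sinh(k(x-x'))/k$, we obtain
$$s^{-k}H(s)\le\int_0^ss'^{-k}\big(1_EH+\bar{\mathcal R}\big)\frac{ds'}{s'} .$$
Gronwall's inequality and (4.4) now give
$$s^{-k}H(s)\le e^{|E|}\int_0^rs'^{-k}\bar{\mathcal R}\,\frac{ds'}{s'}\lessapprox\lambda^{1/16}|\log\lambda| .$$
This closes the assumption $\bar h\le\pi/8$ by continuity, and shows that $|h|\le\lambda^{1/20}r^k$. By property 1, for some $\gamma>0$,
$$|\Sigma|\lesssim e^{-\gamma t}\,\delta\,r^{k-3/2}\qquad(r\le\delta/4). \tag{4.12}$$

*Step 2: the region $r\ge\delta(t)/4$.* Here $\mathcal R(U)=0$, so $|\Sigma|\le(k^2+\frac14)r^{-2}|G|$. Using the modified Bessel function $\mathsf I_{k+1}$, put
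$$\mathcal W=e^{-\gamma t}r^{1/2}\,\mathsf I_{k+1}(\gamma r)\simeq e^{-\gamma(t-r)}\min(1,r^{k+3/2}).$$
Bessel's equation gives
$$\mathcal W=\big((k+1)^2-\tfrac14\big)\,\mathcal I(r^{-2}\mathcal W).$$

The part of $\Delta(t,r)$ covered by (4.12) contributes $O(\mathcal W(t,r))$ to $\mathcal I\Sigma$. For $r\le1$, this holds because $\delta(t')\le\delta(t)+r\le5r$ on the triangle. For $r\ge1$, the contribution is at most $C\int_{t-r}^\infty e^{-\gamma t'}dt'$.

Fix any triangle in $\Omega$, and let $m_*<\infty$ be the supremum of $|G|/\mathcal W$ over its part with $r\ge\delta/4$. Then
$$m_*\le C+\frac{k^2+\frac14}{(k+1)^2-\frac14}\,m_* .$$
So $m_*\lesssim1$, independently of the triangle.

Combining the two steps, on all of $\Omega$ we have
$$|G|\lesssim e^{-\gamma(t-r)}\min(1,r^{3/2}),\qquad |\Sigma|\lesssim e^{-\gamma(t-r)}\min(r^{-1/2},r^{-2}).$$
By (4.1), $|\partial G|\lesssim e^{-\gamma(t-r)}\min(1,r^{1/2})$. This proves (4.11). ∎

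### 4.4 Induction and extension

Let $R(t)=1-t$ if $T=1$, and $R(t)=t/2$ if $T=\infty$. Properties 1 and 2 of Lemma 9 give
$$\big\|\big(\chi(r/r_1)\zeta-(Q_\Lambda-\pi),\ \partial_t(\chi(r/r_1)\zeta)\big)\big\|_{\mathcal E}\lessapprox r_1+\frac\lambda{r_1}+\lambda^{1/2}|\log\lambda| .$$
Together with (4.11), this yields
$$(\tilde u,\tilde u_t)=\vec u+(Q_\Lambda-\pi,0)+o(1)\quad\text{in }\mathcal E(r<R(t)),\quad\text{as }t\to T. \tag{4.13}$$

Start from $u^{(0)}=\pi-Q$. Its axis data $(\pi,-2)$ are admissible, with $\delta=1$ when $k=2$. Given $u^{(n)}$, apply Lemmas 9 and 10 and set
$$u^{(n+1)}=\pi-\widetilde{u^{(n)}} .$$
Its axis data are $(\pi,-\tilde\alpha)$, so the construction can be repeated. Taking $M$ larger at each step, we get scales with $\Lambda_1\ll\min(1,R(t))$ and $\Lambda_{n+1}\ll\Lambda_n$. By (4.13),
$$\vec u^{(n)}=\big(\pi-Q_{\Lambda_n}+Q_{\Lambda_{n-1}}-\dots+(-1)^{n+1}Q,\ 0\big)+o(1)\quad\text{in }\mathcal E(r<R(t)). \tag{4.14}$$
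It remains to extend $u^{(n)}$ to all radii with finite energy.

*Finite time.* Let $T=1$, $n\ge1$ and $t_1=(1+t_0)/2$. The cone $\{t\ge t_1,\ 0<r<1-t\}$ lies in $\Omega$. By (4.11), $\vec u^{(n)}(t_1)$ has finite energy on its base. Extend it to finite energy data on $(0,\infty)$.

By uniqueness and finite speed of propagation, the resulting solution equals $u^{(n)}$ in the cone. It does not concentrate energy before $t=1$, and by (4.14) it does so at $t=1$. Hence $T_+=1$. Since $\|(Q,0)\|_{\mathcal E(r<1-t)}\to0$, formula (4.14) exhibits $n$ alternating bubbles.

*Infinite time.* Let $T=\infty$. By (4.11), the energy of $u^{(n)}(t)$ on $r\le t-t_0$ is bounded uniformly in $t$. Take $t_i\to\infty$, extend $\vec u^{(n)}(t_i)$ to data of uniformly bounded energy, and solve backwards.

By finite speed of propagation, the resulting solutions equal $u^{(n)}$ on $\Omega\cap\{t\le t_i\}$. They therefore do not concentrate energy, and they exist on $[t_0+1,t_i]$. By energy conservation and the Arzelà–Ascoli theorem, a subsequence converges locally uniformly on $\{t\ge t_0+1,\ r>0\}$. The limit is a weak solution of bounded energy that equals $u^{(n)}$ in $\Omega$.

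Away from the axis, (1.1) is a one-dimensional wave equation with a Lipschitz nonlinearity, and such weak solutions are unique. Near the axis the limit is $u^{(n)}$. So the limit is the finite energy solution with its data at $t_0+1$, and $T_+=\infty$. Formula (4.14) exhibits $n+1$ alternating bubbles.

In both cases, (4.14) and the sum of bubbles in Theorem A approximate the solution uniformly on $r<R(t)$. The pattern can be read off from the successive passages of $r\mapsto u(t,r)$ between the $\pi/4$-neighbourhoods of points of $\pi\mathbb Z$. So the two patterns agree. Replacing $u$ by $-u$ gives the other alternating pattern of the same length. This proves Theorem 2. ∎
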